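# The moving sofa problem for right and obtuse corners: exact solution and uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baek proved that Gerver's sofa has the largest area among shapes that can pass a right-angled corner. We solve the problem for every corner angle in $[90^\circ,180^\circ)$ and prove that the optimal sofa is unique. At $90^\circ$ this gives the uniqueness conjectured by Gerver. Above a critical angle of about $111.1^\circ$, the optimal sofa and its area have closed forms. The proof uses no computer assistance.

## 1. Introduction

Fix $\beta\in(0,\pi/2]$ and put $s=\sin\beta$, $c=\cos\beta$. Points are written $z=(x,y)$, area is $|\cdot|$, and
$$n_\theta=(\sin\theta,\cos\theta),\qquad e_\theta=(\cos\theta,-\sin\theta),\qquad\text{so that}\quad e_t\cdot n_\theta=\sin(\theta-t).$$
The hallway of unit width that turns through the angle $\beta$ is
$$L=\{z:\ 0\le\max(z\cdot n_0,\ z\cdot n_{-\beta})\le1\}.$$
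Its corner has interior angle $\pi-\beta$. Its arms are $L\cap\{z\cdot n_0\ge0\}$ and $L\cap\{z\cdot n_{-\beta}\ge0\}$.

A *sofa* is a nonempty closed connected set that a continuous rigid motion carries inside $L$ from the first arm to the second. A sofa is compact, because it lies both in a strip and in a union of at most two strips transverse to that one. Let $\alpha(\beta)$ be the supremum of the areas of sofas.

### Previous results

Moser [8] asked for $\alpha(\pi/2)$. Improving on Hammersley [5], Gerver [4] constructed a sofa of area $2.2195\ldots$ and conjectured that it is the unique maximizer. Romik [9] rederived it from differential equations, and Kallus and Romik [7] proved $\alpha(\pi/2)\le2.37$.

Baek [1] proved that Gerver's sofa is optimal. His argument studies maximizers obtained as limits of optimal polygons, and his theorem does not assert uniqueness. Trela [11] certified the properties of Gerver's sofa used in that proof.

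For $\beta<\pi/2$, the best results I know are He's numerical local optima [6], computed under the assumption that the sofa makes a full turn. I know of no earlier determination of $\alpha(\beta)$ for any such $\beta$.

### New results

Let $h$ be a Lipschitz function on $[-\beta,\beta]$. Put $H=h-1$ and, where it is defined, $r=h''+h$. For $0\le t\le\beta$, the open wedge
$$Q_t=\{z:\ z\cdot n_t<H(t),\ \ z\cdot n_{t-\beta}<H(t-\beta)\}$$
has an apex $p(t)=(X(t),Y(t))$, which will be the inner corner of the hallway as seen from the sofa. Differentiating the two equations for the apex gives $p'=a\,e_t+b\,e_{t-\beta}$, where
$$s^2a(t)=H(t)-cH(t-\beta)-sH'(t-\beta),\qquad s^2b(t)=H(t-\beta)-cH(t)+sH'(t).\tag{1}$$
The envelope of the lines $z\cdot n_t=H(t)$ is $B(t)=H(t)n_t+H'(t)e_t$. Direct calculation gives
$$B=p+sb\,e_t,\qquad B'=(r-1)e_t,\qquad sb'=r-1-a-cb.\tag{2}$$
The reflection $h(\theta)\mapsto h(-\theta)$ exchanges $a(t)$ and $b(\beta-t)$. When $h(0)=1$, put
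$$S(h)=\{z:\ y\ge0,\ z\cdot n_\theta\le h(\theta)\text{ for }|\theta|\le\beta\}\setminus\bigcup_{0<t<\beta}Q_t .$$
Let $\beta_0\approx68.9^\circ$ be the unique root in $(0,\pi/2)$ of $\exp(\beta\cot\beta)=2\cos\beta+\sin^2\beta$ (see Lemma 11).

**Theorem.** *For every $\beta\in(0,\pi/2]$ there is, up to rigid motions, exactly one sofa of maximum area. It is $S(h_\beta)$ for an even function $h_\beta$, and*
$$\alpha(\beta)=h_\beta(\beta)\cot\beta+\int_0^\beta h_\beta .\tag{3}$$

**(i)** *If $\beta\le\beta_0$, then*
$$h_\beta(\theta)=\cos\theta+\frac{\exp(|\theta|\cot\beta)-1}{\cos\beta},\tag{4}$$
$$\alpha(\beta)=\frac{\exp(\beta\cot\beta)-\sin^2\beta-\beta\sin\beta\cos\beta}{\sin\beta\,\cos^2\beta}.\tag{5}$$

**(ii)** *If $\beta>\beta_0$, consider triples $(h,\varphi,\vartheta)$ with $h$ even and $C^{1,1}$ on $[0,\beta]$, $a\ge0$, $0<\varphi<\beta/2$ and $0<\vartheta<\beta-\varphi$. Put $\bar a=a\mathbf 1_{(\varphi,\beta-\varphi)}$. Exactly one such triple satisfies*
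$$\begin{gathered}r=\tfrac12(1+\bar a)\ \text{ a.e. on }(0,\vartheta),\qquad r=\bar a\ \text{ a.e. on }(\vartheta,\beta),\\ h(0)=1,\qquad sh'(\beta)=ch(\beta),\qquad B(\vartheta)=p(\beta-\varphi),\end{gathered}\tag{6}$$
*and its function $h$ is $h_\beta$.*

By [1, Theorem 1.1.1], Gerver's sofa has maximum area when $\beta=\pi/2$. Hence:

**Corollary.** *Every sofa of maximum area for the right-angled hallway is congruent to Gerver's sofa.*

In case (i), the sofa is bounded by three segments, the curve $p$, and two arcs parallel to logarithmic spirals. Formula (5) shows that $\beta\,\alpha(\beta)\to\mathrm e$ as $\beta\to0$. It also agrees with He's computations:

| Corner angle | Formula (5) | Finest discretization in [6] |
|---|---|---|
| $120^\circ$ | 2.89631 | 2.89632 |
| $135^\circ$ | 3.67860 | 3.67861 |
| $150^\circ$ | 5.33309 | 5.33310 |

In case (ii), the pair $(h(t),h(\beta-t))$ solves a linear system with constant coefficients on each of at most five intervals. So, like Gerver's sofa, the solution is piecewise elementary with implicitly defined switching angles. Acute corners are not treated here.

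### Method and tools

The proof of the Theorem uses no result of [1], but it takes several ideas from that paper:

- the decomposition into a cap and a niche;
- the use of balanced edges to force a full turn;
- a differential inequality for the path of the corner;
- a concave upper bound built from a core and two tails.

The balance equations go back to [4, 9]. There are two main new ingredients. The first is a variational argument that applies to *every* maximizer (Sections 3 and 4). The second is that the area functional *itself* is strictly concave on a convex class containing all maximizers (Sections 5 and 6), so no candidate shape is needed in advance.

We use the area formula for Lipschitz maps [3, §3.3] and standard facts about planar convex bodies [10]. If $K$ has support function $h(\theta)=\max_Kz\cdot n_\theta$, then its surface area measure is the distribution $\sigma=h''+h$, and $|K|=\frac12\int h\,d\sigma$. The face with normal $n_\theta$ has endpoints $h(\theta)n_\theta+h'(\theta\pm)e_\theta$.

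We also use *Aleksandrov's lemma* [10, §7.5]. Let $K=\bigcap_{\theta\in\Omega}\{z\cdot n_\theta\le h(\theta)\}$ be compact with nonempty interior, where $\Omega$ is a closed set of angles. Then $\sigma$ is concentrated on $\Omega$. For continuous $\psi$, replacing $h$ by $h+\varepsilon\psi$ in this intersection gives a set of area $|K|+\varepsilon\int\psi\,d\sigma+o(\varepsilon)$.

## 2. Reduction to caps

Let $0\le\gamma<\beta$. This parameter will be the amount by which a sofa falls short of a full turn. Put $J_\gamma=[\gamma-\beta,0]\cup[\gamma,\beta]$. For a nonempty compact set $C$ with support function $h=h_C$, define
$$\widehat C=\bigcap_{\theta\in J_\gamma}\{z\cdot n_\theta\le h(\theta)\},\qquad F(C)=\bigcap_{\theta\in\{0,\gamma\}}\{z\cdot n_\theta\ge h(\theta)-1\},\qquad U(C)=\bigcup_{\gamma<t<\beta}Q_t .$$
The sets $\widehat C$ and $U(C)$ are stable under downward translations, and $F(C)$ is stable under upward translations.

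A *cap* is a compact convex set $K$ with $K=F(K)\cap\widehat K$. Its *niche* is $N(K)=F(K)\cap U(K)$. Put
$$A(\gamma,K)=|K|-|N(K)|,\qquad m=\sup_{\gamma,K}A(\gamma,K).$$
If $C\subset F(C)$, then $F(C)\cap\widehat C$ is a cap, called the cap of $C$. Its support function agrees with $h_C$ on $J_\gamma$.

**Lemma 1.** *Let $C\subset F(C)$ have cap $K$.*

*(a) Every $z\in N(K)$ has points of $C$ strictly to its left and strictly to its right.*

*(b) If $C$ is connected and disjoint from $U(C)$, then $|C|\le A(\gamma,K)$.*

*(c) If $C$ is convex and $F'=\{z\cdot n_0\ge f_0,\ z\cdot n_\gamma\ge f_1\}$ satisfies $C\subset F'\subset F(C)$, then $|C|-|F'\cap U(C)|\le m$.*

*Proof.* (a) Let $z\in Q_t\cap F(C)$ and $\theta\in\{t,t-\beta\}$. Choose $P\in C$ with $P\cdot n_\theta=h(\theta)$. Then $(P-z)\cdot n_\theta>1$ and $(P-z)\cdot n_0\le1$, so $(x_P-x_z)\sin\theta>0$. The two values of $\sin\theta$ have opposite signs.

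(b) Suppose $z\in N(K)\setminus K$. The upward ray from $z$ misses $\widehat C$, and the downward ray lies in $U(C)$. By (a), the vertical line through $z$ disconnects $C$, which is impossible. So $N(K)\subset K$, and $C\subset K\setminus N(K)$ gives the claim.

(c) Let $z\in N(K)\setminus F'$. By (a), the vertical line through $z$ meets $C$. It does so above $z$, because $C\subset F'$ and $F'$ is stable upward. Hence $z\in K$. It follows that
$$A(\gamma,K)\ge|K\cap F'|-|N(K)\cap F'|\ge|C|-|F'\cap U(C)|.\qquad\blacksquare$$

**Lemma 2.** *The supremum $m$ is attained, and $m\ge2+\cot\beta$.*

*Proof.* Following Hammersley, take $\gamma=0$ and $h=1+|\sin\theta|$. This cap has area $2+\beta+\cot\beta$. Its wedges meet $\{y\ge0\}$ in triangles with base $[-1,1]\times\{0\}$ and apex angle $\pi-\beta$. They lie in a circular segment of area $(\beta-sc)/s^2\le\beta$. So this cap has $A\ge2+\cot\beta$.

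Consider any cap with $A\ge2+\cot\beta$. It lies in unit strips with normals $n_0$ and $n_\gamma$, so
$$\sin\gamma\le\frac1{2+\cot\beta}<s.\tag{7}$$
Here we used $1/s=\cot\beta+\tan(\beta/2)$. Thus $t=(\gamma+\beta)/2$ stays away from $0$ and $\beta$.

Let $d\ge|K|$ be the horizontal width of $K$. Join a leftmost and a rightmost point of $K$, and sweep the middle half of this segment upward by $2$. The resulting parallelogram has area $d$ and lies in $F(K)$. It also lies in $Q_t$ if $\frac d4\min(\sin t,\sin(\beta-t))>4$, and this would give $A\le0$. So $d$ is bounded.

By Blaschke's selection theorem, a maximizing sequence $(\gamma_j,K_j)$ has, after translations, a subsequence converging to some $(\gamma,C)$ with $\gamma<\beta$ and $C\subset F(C)$. Every point of $U(C)\cap\operatorname{int}F(C)$ eventually lies in $N(K_j)$. By Fatou's lemma, the cap of $C$ attains $m$. ∎

**Lemma 3.** *If a sofa $S$ has $|S|\ge2+\cot\beta$, then after a rigid motion $S\subset F(S)$ and $S\cap U(S)=\emptyset$ for some $\gamma\in[0,\beta)$. Consequently $\alpha(\beta)\le m$.*

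*Proof.* In the frame of $S$, the hallway has normals $n_t$ and $n_{t-\beta}$, where $t$ varies continuously from $0$ to some $\omega\in\mathbb R$. The sofa lies in unit strips with normals $n_0$ and $n_{\omega-\beta}$.

If $t$ takes the value $(\beta-\pi)/2$, the horizontal sections of the hallway at that moment have length $\sec(\beta/2)$, so $|S|\le\sqrt2$. If $(\beta-\pi)/2<\omega\le0$, then $|S|\le1/\sin(\beta-\omega)\le\max(1/s,\sqrt2)$. Both bounds contradict the hypothesis, so $\omega>0$.

Put $\gamma=\max(\beta-\omega,0)$ and rotate the frame so that all angles increase by $\gamma$. Then $S\subset F(S)$. For each $t\in(\gamma,\beta)$, $S$ lies in some hallway
$$\{0\le\max(z\cdot n_t-k_1,\ z\cdot n_{t-\beta}-k_2)\le1\}.$$
This forces $H(t)\le k_1$ and $H(t-\beta)\le k_2$, so $S$ misses $Q_t$. Lemmas 1(b) and 2 give the last assertion. ∎

## 3. Every maximizer makes a full turn

**Proposition 4.** *If $A(\gamma,K)=m$, then $\gamma=0$.*

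*Proof.* Suppose $\gamma>0$. By (7), $\gamma\le\pi/6$. Put $\eta=\tan(\gamma/2)$ and $\tau=\tan(\beta/2)$, so that $\eta<\tau\le1$. Translate so that $h(0)=h(\gamma)=1$, and write $F=F(K)$, $U=U(K)$.

The cap lies in the rhombus $\{0\le z\cdot n_0\le1,\ 0\le z\cdot n_\gamma\le1\}$, whose obtuse vertices are $O=(0,0)$ and $o=(\eta,1)$. Reflection in the line $Oo$ sends $n_\theta$ to $n_{\gamma-\theta}$ and preserves $A$. So we may assume $h(\beta)\ge h(\gamma-\beta)$.

*Step 1: $h(\beta)>1+\eta s$.* Suppose not. Then the part of $K$ to the right of $Oo$, and the mirror image of the other part, both lie in the trapezoid
$$\{0\le y\le1,\ x\ge\eta y,\ (x-\eta)s+yc\le1\},$$
which has area $\frac12(\eta+2\tau+\cot\beta)$. The constraint $z\cdot n_\gamma\le1$ removes from it the triangle with vertices $o$, $o+(\tau,0)$, $o+(\tau,-\tau\tan\gamma)$, whose area is at least $\tau^2\eta$. Hence
$$|K|\le\cot\beta+2\tau+\eta(1-2\tau^2)<2+\cot\beta .$$
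The last inequality is clear if $2\tau^2>1$, and otherwise follows from $\sqrt2+\tan(\pi/12)<2$. This contradicts Lemma 2.

*Step 2: the bottom edge.* The cap touches both sides of the rhombus through $o$. Therefore $h(\theta)\ge o\cdot n_\theta\ge0$ on $J_\gamma$, and $o,O\in K$. Since $e_\beta\cdot n_\theta\le0$ on $J_\gamma$, we can slide a point of the face with normal $n_\beta$ in the direction $e_\beta$ down to $y=0$. This shows that $E=(x_E,0)\in K$, where $x_E=h(\beta)/s$.

The supporting lines with normals $n_\gamma$ and $n_\beta$ meet at a point $R=o+d\,e_\gamma$. Step 1 gives $d\sin(\beta-\gamma)>1-c$, so $d>\tau$. Also $y_R=1-d\sin\gamma\ge0$, because $K$ lies in the rhombus. Put $\xi=x_R-\sqrt{1-y_R^2}$, so that $(\xi,0)$ is at distance $1$ from $R$. Then
$$h(t)-1\le R\cdot n_t-1\le\xi\sin t\qquad(\gamma\le t\le\beta).\tag{8}$$
Taking $t=\beta$ gives $\xi>\eta$. Since $x_E\ge x_R$, we also have
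$$x_E-\xi\ge\sqrt{1-y_R}>\sqrt{\tau\sin\gamma}>\eta .$$

*Step 3: lowering the horizontal strip.* Let $w\ge0$ be the length of $K\cap\{y=1\}$. For small $\varepsilon>0$ put
$$F'=\{y\ge-\varepsilon,\ z\cdot n_\gamma\ge0\},\qquad C=F'\cap\widehat K\cap\{y\le1-\varepsilon\}.$$
Then $|C|\ge|K|+\varepsilon(x_E-w)-o(\varepsilon)$ and $U(C)\subset U$. By (8), $|(F'\setminus F)\cap U|\le\varepsilon\xi+O(\varepsilon^2)$. So Lemma 1(c) gives $w\ge x_E-\xi>\eta$.

Thus $K$ contains the point $(\eta-w,1)$, which has negative abscissa. Hence $h(-\delta)>1$ for small $\delta>0$. Together with Step 1, this puts the segment $I=[0,\eta]\times\{0\}$ inside $Q_{\beta-\delta}$ for small $\delta$. So $U$ contains a neighbourhood of $I$.

*Step 4: turning further.* Now put
$$F'=\{(z-o)\cdot n_\varepsilon\ge-1,\ z\cdot n_\gamma\ge0\},\qquad C=F'\cap\widehat K .$$
Let $U'$ be the union of the wedges of $C$ over $\gamma<t<\beta+\varepsilon$. The sets $C$ are uniformly bounded, and $h_C(\theta)\le o\cdot n_\theta$ for $0\le\theta\le\gamma$. Apply Lemma 1(c) with parameter $\gamma-\varepsilon$, in the frame where all angles are reduced by $\varepsilon$. It gives
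$$\int_{F'}(\mathbf 1_{\widehat K}-\mathbf 1_{U'})\le m=\int_F(\mathbf 1_{\widehat K}-\mathbf 1_U).\tag{9}$$
We compare the two sides for small $\varepsilon$.

- The set $F\setminus F'$ lies within $O(\varepsilon)$ of $I$, hence in $U$. It contributes at most $0$ to the right side.
- On $F\cap F'$ we have $U'\subset U$. Indeed, a wedge of $C$ with $t<\beta$ lies in $U$. A point of $F\cap F'$ in a wedge with $t\ge\beta$ satisfies $(z-o)\cdot n_\theta<-1$ for some $\theta\in[0,\varepsilon]$, but not for $\theta=0$ or $\theta=\varepsilon$. It is therefore within $O(\varepsilon)$ of $o-n_0\in I$, and so lies in $U$.
- The set $F'\setminus F$ lies in $\{x>0,\ -x\tan\varepsilon\le y<0\}$. In this region $\widehat K$ contains all points with $x\le x_E$. By (8), $h_C(t)-1\le\xi\sin t+O(\varepsilon)$ for $\gamma<t<\beta+\varepsilon$, so points of $U'$ in this region have $x\le\xi+O(\varepsilon)$. Since $\eta<\xi<x_E$, the set $F'\setminus F$ contributes a strictly positive amount to the left side.

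These three facts contradict (9). ∎

## 4. Regularity of maximizers

From now on $\gamma=0$ and $h(0)=1$. For any Lipschitz $h$ with $h(0)=1$, put $N(h)=\{y>0\}\cap\bigcup_{0<t<\beta}Q_t$. For a cap, this is the niche up to a null set.

**Lemma 5.** *For a maximizing cap, $\sigma$ has a bounded density $r$ on $(0,\beta]$, and almost everywhere*
$$r\le|a|\,\mathbf 1_{\{ab\ge0\}}+(1-r)_+\mathbf 1_{\{b\ge0\}}.\tag{10}$$

*Proof.* The function $h$ is semiconvex, and $r=h''+h$, defined pointwise almost everywhere, is the density of the absolutely continuous part of $\sigma$. Let $\psi$ be smooth on $[-\beta,\beta]$ and zero on $[-\beta,0]$. Mark the objects belonging to $h+\lambda\psi$ with a subscript $\lambda$.

Apply Lemma 1(c) to $C=\{y\ge0,\ z\cdot n_\theta\le h(\theta)+\varepsilon\psi(\theta)\text{ for }|\theta|\le\beta\}$ and $F'=\{y\ge0\}$. With Aleksandrov's lemma, this gives
$$\varepsilon\int\psi\,d\sigma\le|N(h+\varepsilon\psi)|-|N(h)|+o(\varepsilon)\qquad(\varepsilon\downarrow0).\tag{11}$$

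Now let $\psi\ge0$ and $z\in N(h+\varepsilon\psi)\setminus N(h)$. Let $\lambda\in[0,\varepsilon)$ be the largest value with $z\notin N(h+\lambda\psi)$. Put
$$f(t)=H_\lambda(t)-z\cdot n_t,\qquad g(t)=H(t-\beta)-z\cdot n_{t-\beta}.$$
Then $\min(f,g)\le0$ everywhere. For $\lambda_j\downarrow\lambda$ there are $t_j$ with $g(t_j)>0$ and $f(t_j)+(\lambda_j-\lambda)\psi(t_j)>0$. A limit point $t$ satisfies $f(t)=0\le g(t)$. It lies in $(0,\beta)$, since $f(0)=g(\beta)=-y<0$. There are two cases.

*Case $g(t)=0$.* Then $z=p_\lambda(t)$. For $t$ outside a fixed null set, $f'(t)=sb_\lambda(t)$ and $g'(t)=-sa_\lambda(t)$. These cannot have the same strict sign, so $a_\lambda b_\lambda\ge0$. The map $(t,\lambda)\mapsto p_\lambda(t)$ is Lipschitz, and $\partial_\lambda p_\lambda=\psi(t)e_{t-\beta}/s$. Since $\det(e_t,e_{t-\beta})=s$, its Jacobian has absolute value $\psi|a_\lambda|$.

*Case $g(t)>0$.* Then $f$ has a local maximum $0$ at $t$. For some constant $k$, the function $f(t')+k(t'-t)^2$ is convex and, near $t$, lies between $0$ and $k(t'-t)^2$. Hence $f'(t)=0$, and the one-sided derivatives of $f$ at $t'$ are $O(|t'-t|)$. So $z=B_\lambda(t)$, and $t$ belongs to one of the sets
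$$T_j=\{t:\ |h'(t'+)-h'(t+)|\le j|t'-t|\text{ whenever }|t'-t|<1/j\}.$$
On $T_j\times[0,\varepsilon]$, the map $(t,\lambda)\mapsto B_\lambda(t)$ is Lipschitz. By (2), its Jacobian has absolute value $\psi|1-r_\lambda|$. Moreover $s^2b_\lambda(t)=g(t)>0$, and $r_\lambda(t)-1=f''(t)\le0$ for $t$ outside a fixed null set.

Lipschitz maps send null sets to null sets, so the area formula gives
$$|N(h+\varepsilon\psi)\setminus N(h)|\le\int_0^\varepsilon\!\!\int_0^\beta\psi\Big(|a_\lambda|\mathbf 1_{\{a_\lambda b_\lambda\ge0\}}+(1-r_\lambda)_+\mathbf 1_{\{b_\lambda\ge0\}}\Big)\,dt\,d\lambda .$$
The integrand is bounded and upper semicontinuous in $\lambda$. Divide by $\varepsilon$, let $\varepsilon\downarrow0$, and use (11) and Fatou's lemma. We find that on $(0,\beta]$ the measure $\sigma$ is at most $dt$ times the right side of (10), which is a bounded function. ∎

Let $\mathcal C$ be the set of continuous functions $h$ on $[-\beta,\beta]$ such that:

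- $h(0)=1$, and $h$ is $C^{1,1}$ on $[-\beta,0]$ and on $[0,\beta]$;
- $a$ is nonnegative and strictly increasing;
- $b$ is nonnegative and strictly decreasing.

By (1), $\mathcal C$ is convex. Its members need not be support functions. Define
$$V(h)=\frac12\int_{-\beta}^\beta(h^2-h'^2)+\frac{\cot\beta}2\big(h(\beta)^2+h(-\beta)^2\big),\qquad\mathcal A(h)=V(h)-|N(h)| .$$

**Proposition 6.** *The support function of a maximizing cap $K$ lies in $\mathcal C$. It satisfies $sh'(\pm\beta)=\pm c\,h(\pm\beta)$ and $|K|=V(h)$.*

*Proof.* By Lemma 5 and its mirror image, $h$ is $C^{1,1}$ on each half, and $\sigma$ has no atoms at $\pm\beta$. So the face with normal $n_\beta$ is the single point $h(\beta)n_\beta+h'(\beta)e_\beta$. As in Step 2 above, this face contains $E=(h(\beta)/s,0)$. This and its mirror image give the boundary conditions, which by (1) say that $b(\beta)=a(0)=c/s^2$.

The measure $\sigma$ is concentrated on $(-\beta,\beta)$ and on the downward normal, where the support function vanishes. Integrating $\frac12\int h\,d\sigma$ by parts gives $|K|=V(h)$.

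Let $M$ be the maximum of the negative parts $a_-$ and $b_-$ on $[0,\beta]$. We have
$$s^2b(t)+1-c=h(t-\beta)-\big(h(t)n_t+h'(t)e_t\big)\cdot n_{t-\beta}\ge0,$$
and similarly for $a$. So $(1+c)M\le1$. Where $b<0$, (10) gives $r\le a_-$, and then (2) gives
$$sb'\le2a_--1+cM\le2a_--M .$$
Since $b(\beta)\ge0$, this and its mirror image yield
$$b_-(t)\le\frac1s\int_t^\beta(2a_--M)_+,\qquad a_-(t)\le\frac1s\int_0^t(2b_--M)_+ .$$
The second inequality gives $a_-(t)\le M\min(t/s,1)$. Inserting this in the first,
$$b_-\le\Big(\frac14+\frac\beta s-1\Big)M\le\Big(\frac\pi2-\frac34\Big)M .$$
By symmetry the same bound holds for $a_-$. Since $\pi/2-3/4<1$, we get $M=0$.

Now (10) gives $r\le a+(1-r)_+$, hence $r\le a+\frac12$. By (2), $sb'\le-\frac12$. By symmetry, $sa'\ge\frac12$. ∎

## 5. The shape of the niche

Let $h\in\mathcal C$. For $|\theta|<\pi/2$, the line $z\cdot n_\theta=H(\theta)$ is the graph of
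$$\ell_\theta(x)=\frac{H(\theta)-x\sin\theta}{\cos\theta}.$$
In particular $\ell_0=0$. We have $N(h)=\{0<y<\nu(x)\}$, where
$$\nu(x)=\sup_{0<t<\beta}\big(\min(\ell_t(x),\ell_{t-\beta}(x))\big)_+ .\tag{12}$$

For $0<t<\beta$ we have $a,b>0$. So $p'(t)$ is a positive multiple of $e_{\chi(t)}$ for some $\chi(t)\in(t-\beta,t)$. Since $a/b$ increases, $\chi$ is strictly increasing. Thus $X'>0$ on $(0,\beta)$, and $p$ traces the graph of a strictly concave function. Since $Y(0)=Y(\beta)=0$, the function $Y$ is positive on $(0,\beta)$. It has a unique maximum, at the point $t_*$ where $\chi(t_*)=0$.

For $0<\theta<\beta$, the function $t\mapsto p(t)\cdot n_\theta$ equals $H(\theta)$ at $t=\theta$, and its derivative has the sign of $\theta-\chi(t)$. Hence:

> $(\ast)$ If $0<\theta<t<\beta$ and $p(t)\cdot n_\theta\le H(\theta)$, then $\chi(t)>\theta$, and $p(t')\cdot n_\theta<H(\theta)$ for all $t'\in(t,\beta]$.

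Call $t\in(0,\beta)$ *right-hidden* if $p(t)\cdot n_\theta<H(\theta)$ for some $\theta\in(0,t)$. By $(\ast)$, the right-hidden parameters form an interval $(v,\beta)$ with $t_*\le v\le\beta$. Put
$$D(\theta)=p(v)\cdot n_\theta-H(\theta).$$
Then $D\ge0$ on $[0,v]$, $D(v)=0$, and $D''+D=1-r$. Let $\vartheta$ be the smallest zero of $D$ in $[0,v]$. If $v=\beta$, then $\vartheta=0$.

Suppose $v<\beta$. Take $t_j\downarrow v$, hidden by angles $\theta_j<\chi(t_j)$. A limit point of the $\theta_j$ is a zero of $D$ that is at most $\chi(v)<v$. Also $D(0)=Y(v)>0$. Therefore
$$0<\vartheta<v,\qquad D(\vartheta)=D'(\vartheta)=0,\qquad\text{that is,}\quad B(\vartheta)=p(v).\tag{13}$$
By $(\ast)$, $\chi(v)>\vartheta>0$. So $v>t_*$ in all cases. The mirror construction defines $u\in[0,t_*)$ and an angle $\vartheta^*$.

**Lemma 7.** *The function $\nu$ is continuous. Over $[X(u),X(v)]$ its graph is $p([u,v])$. Outside this interval,*
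$$\nu(x)=\max_{0\le\theta\le\vartheta}\ell_\theta(x)\quad(x>X(v)),\qquad\nu(x)=\max_{-\vartheta^*\le\theta\le0}\ell_\theta(x)\quad(x<X(u)).$$
*At $x=X(t_0)$ with $u<t_0<v$, the supremum in (12) is attained only at $t=t_0$. If $x>X(v)$ and $\nu(x)>0$, it is attained only in $(0,\vartheta]$.*

*Proof.* Let $u<t_0<v$. For $0<t<t_0$ we have $p(t_0)\cdot n_t>H(t)$, since otherwise $(\ast)$ would make every parameter after $t_0$ right-hidden. By symmetry, $p(t_0)\cdot n_{t-\beta}>H(t-\beta)$ for $t_0<t<\beta$. This proves the assertions at $X(t_0)$. Since the wedges are open, the formula $\nu(X(t_0))=Y(t_0)$ extends to $t_0=u$ and $t_0=v$.

Let $x>X(v)$. For $t\le v$, the minimum in (12) is $\ell_t(x)$. If $\vartheta<t\le v$, then $\ell_t(x)<\ell_\vartheta(x)$, because $\ell_t(X(v))\le Y(v)=\ell_\vartheta(X(v))$ and $\ell_t$ is steeper.

Finally let $t>v$. By $(\ast)$, the arc $p((v,\beta])$ lies strictly below $\ell_\vartheta$. If $x\ge X(t)$, this gives $\ell_t(x)<\ell_\vartheta(x)$. If $X(v)<x<X(t)$, the minimum in (12) is at most $Y(t)$. This is less than the height of the arc at $x$, and so less than $\ell_\vartheta(x)$.

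The left side is symmetric. The formulas agree at $X(u)$ and $X(v)$, which gives continuity. ∎

Each wedge meets $\{y>0\}$ in a nonempty triangle with apex on $p$. It follows that $\{\nu>0\}$ is the bounded interval $(x_0,x_1)$, where
$$x_0=\inf_{\theta<0}\frac{H(\theta)}{\sin\theta},\qquad x_1=\sup_{\theta>0}\frac{H(\theta)}{\sin\theta}.$$
The graphs of $\nu$ over $[x_0,X(u)]$ and $[X(v),x_1]$ are convex arcs, possibly single points. We call them the *tails*. Let $\mu$ be the image of arc length on the tails under the map that sends a point to the angle $\theta$ of its upward normal $n_\theta$. The measure $\mu$ is concentrated on $[-\vartheta^*,0)\cup(0,\vartheta]$.

## 6. Concavity and first variation

**Proposition 8.** *The functional $\mathcal A$ is strictly concave along the segment joining $h_1,h_2\in\mathcal C$, unless $h_2-h_1$ is a multiple of $\sin\theta$, that is, a horizontal translation.*

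*Proof.* Let $h_0$ be an interior point of the segment, and freeze its parameters $u,v,\vartheta,\vartheta^*$. For $h\in\mathcal C$, with $X,Y,\ell_\theta$ computed from $h$, define
$$\mathcal Q(h)=V(h)-\int_u^vYX'\,dt-\int_0^\infty\max_{0\le\theta\le\vartheta}\ell_\theta(X(v)+\xi)\,d\xi-\int_0^\infty\max_{-\vartheta^*\le\theta\le0}\ell_\theta(X(u)-\xi)\,d\xi .$$
Since $X$ is increasing, the three integrals are areas of disjoint parts of $N(h)$. So $\mathcal Q\ge\mathcal A$ on $\mathcal C$, with equality at $h_0$ by Lemma 7. It therefore suffices to prove that $\mathcal Q$ is strictly concave along the segment.

The last two integrands are maxima of affine functions of $h$, so those integrals are convex in $h$. The remaining terms are quadratic. Put $\delta=h_2-h_1$ and $w=\delta'-\delta\cot\theta$. Since $\delta(0)=0$, the identity $w^2=\delta'^2-\delta^2-(\delta^2\cot\theta)'$ gives $V(\delta)=-\frac12\int w^2$. So along $h_1+\lambda\delta$, the coefficient of $\lambda^2$ in the quadratic terms is
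$$-\frac12\int_{-\beta}^\beta w^2-\int_u^v\tilde Y\tilde X'\,dt,\tag{14}$$
where $\tilde X(t)\sin\theta+\tilde Y(t)\cos\theta=\delta(\theta)$ for $\theta=t$ and $\theta=t-\beta$.

Differentiating these two equations gives $\tilde X'\sin\theta+\tilde Y'\cos\theta=w(\theta)+\tilde Y/\sin\theta$. Hence
$$\tilde X'=k_1\Big(\frac{\tilde Y}{\sin t}+w(t)\Big)+k_2\Big(\frac{\tilde Y}{\sin(\beta-t)}-w(t-\beta)\Big),\qquad k_1=\frac{\cos(\beta-t)}s,\quad k_2=\frac{\cos t}s .$$
Therefore $\tilde Y\tilde X'+\frac12w(t)^2+\frac12w(t-\beta)^2$ equals
$$\frac{(w(t)+k_1\tilde Y)^2}2+\frac{(w(t-\beta)-k_2\tilde Y)^2}2+\Big[k_1\Big(\frac1{\sin t}-\frac{k_1}2\Big)+k_2\Big(\frac1{\sin(\beta-t)}-\frac{k_2}2\Big)\Big]\tilde Y^2 .$$
The bracket is positive for $0<t<\beta$, because $0<k_i\le1/s$ and both $\sin t$ and $\sin(\beta-t)$ are at most $s$.

So (14) is negative unless $\tilde Y=0$ on $(u,v)$ and $w=0$ on both halves of $[-\beta,\beta]$. In that case $\delta$ is a multiple of $\sin\theta$ on each half, and $\tilde Y=0$ forces the two multiples to agree. ∎

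**Lemma 9.** *Let $h\in\mathcal C$. Let $\psi$ be continuous on $[-\beta,\beta]$ and $C^1$ on each half, with $\psi(0)=0$. If $\beta=\pi/2$, assume either that $\psi$ vanishes near $\pm\beta$ or that $0<u<v<\beta$. Then*
$$\frac d{d\varepsilon}\Big|_{\varepsilon=0}|N(h+\varepsilon\psi)|=\int_u^v\big(a(t)\psi(t)+b(t)\psi(t-\beta)\big)\,dt+\int\psi\,d\mu .$$

*Proof.* First suppose that $\psi/\cos\theta$ is bounded. The perturbation adds $\varepsilon\psi(\theta)/\cos\theta$ to $\ell_\theta$, so the perturbed function $\nu_\varepsilon$ satisfies $\nu_\varepsilon-\nu=O(\varepsilon)$ uniformly. Since $\psi/\sin\theta$ is bounded, $\nu_\varepsilon$ vanishes outside an $O(\varepsilon)$-neighbourhood of $[x_0,x_1]$. By dominated convergence, it suffices to find $\dot\nu=\partial_\varepsilon\nu_\varepsilon|_{\varepsilon=0}$ almost everywhere on $(x_0,x_1)$.

Fix $x$ in this interval. The apex heights tend to $0$ as $t\to0$ or $t\to\beta$, uniformly for small $\varepsilon$. So the maximizing parameters in (12) stay in a compact subset of $(0,\beta)$. If the maximizer at $\varepsilon=0$ is unique, they converge to it.

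Let $x=X(t_0)$ with $u<t_0<v$. At $t=t_0$,
$$\partial_t\ell_t(x)=\frac{sb}{\cos t}>0,\qquad\partial_t\ell_{t-\beta}(x)=-\frac{sa}{\cos(t-\beta)}<0 .$$
These signs persist near $t_0$ for small $\varepsilon$. So the maximum occurs where the two lines cross, and $(x,\nu_\varepsilon(x))$ lies on the perturbed corner curve $p+\varepsilon\dot p$. Here $s\dot p=\psi(t)e_{t-\beta}-\psi(t-\beta)e_t$. Consequently
$$\dot\nu\,X'=\det(p',\dot p)=a\psi(t_0)+b\psi(t_0-\beta).$$
This gives the first integral.

Let $x\in(X(v),x_1)$ be a point where the convex function $\nu$ is differentiable. By Lemma 7 the maximizer $\theta$ is unique, being determined by $\nu'(x)=-\tan\theta$. Also $\ell_\theta(x)<\ell_{\theta-\beta}(x)$. Hence $\dot\nu=\psi(\theta)/\cos\theta$. Since $dx/\cos\theta$ is arc length, the two tails contribute $\int\psi\,d\mu$.

It remains to treat $\beta=\pi/2$ with $0<u<v<\beta$. Cut $\psi$ off in small neighbourhoods of $\pm\beta$. This leaves the right side unchanged. Within $\{y>0\}$, it changes the perturbed wedges only near $p(\beta)$ and $p(0)$. By $(\ast)$ and its mirror image, these points lie in the open wedges $Q_\vartheta$ and $Q_{\beta-\vartheta^*}$. So the cutoff does not change $N(h+\varepsilon\psi)$ for small $\varepsilon$, and the first case applies. ∎

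## 7. Identification of the maximizer

We need two elementary facts.

**Lemma 10.** *Let $D\in C^{1,1}[t_0,t_1]$, where $0<t_1-t_0<\pi$. Suppose that $D(t_0)=D(t_1)=0$, that $D'(t_0)\ge0$, and that $k=D''+D$ is nonincreasing and nonconstant on $(t_0,t_1)$. Then $D\ge0$. If $D'(t_0)=0$, then also $k(t_0+)>0$.*

*Proof.* The function $q=D/\sin(t-t_0)$ has endpoint values $D'(t_0)$ and $0$, and
$$q'(t)\sin^2(t-t_0)=\int_{t_0}^tk(t')\sin(t'-t_0)\,dt'.$$
So $q'$ can change sign only from positive to negative, which gives $q\ge0$. If $k(t_0+)\le0$, then $q(t_1)<q(t_0+)$, so $D'(t_0)>0$. ∎

**Lemma 11.** *The function $\Phi(\beta)=\beta\cot\beta-\log(2c+s^2)$ has exactly one zero $\beta_0$ in $(0,\pi/2)$. It is positive before $\beta_0$ and negative after it.*

*Proof.* Put $w=1-c$ and $\Psi=s^2\Phi'=sc-\beta+2s^3w/(2-w^2)$. Then
$$\Psi'=\frac{2s^2\,(w^4-w^3-4w^2+10w-4)}{(2-w^2)^2}.$$
The quartic increases from $-4$ to $2$ on $[0,1]$. Since $\Psi(0)=0$ and $\Psi(\pi/2)=2-\pi/2>0$, the function $\Psi$ is first negative and then positive. So $\Phi$ decreases from $1-\log2>0$ and then increases to $\Phi(\pi/2)=0$. ∎

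Call an even $h\in\mathcal C$ *balanced* if $sh'(\beta)=ch(\beta)$ and
$$r\,dt=\bar a\,dt+\mu\quad\text{on }(0,\beta),\qquad\text{where }\bar a=a\mathbf 1_{(u,v)}.\tag{15}$$
For even $h$ we have $u=\beta-v$ and $b(t)=a(\beta-t)$.

Let $h^\circ$ be the right side of (4), read as $\cos\theta+|\theta|$ when $\beta=\pi/2$. (In that limit, (5) becomes $1+\pi^2/8$, the conditional upper bound of [2].) Direct calculation shows that $h^\circ$ satisfies the boundary condition and has
$$r(t)=a(t)=\frac{s^{-2}\exp(t\cot\beta)-1}c\qquad(\text{read as }t\text{ if }\beta=\pi/2).\tag{16}$$
Thus $h^\circ\in\mathcal C$. For $h^\circ$, the function $D^\circ(\theta)=p(\beta)\cdot n_\theta-H(\theta)$ has $D^{\circ\prime}(0+)=(h^\circ(\beta)-2)/s$. This has the sign of $\Phi(\beta)$ when $\beta<\pi/2$, and it is negative when $\beta=\pi/2$. So
$$D^{\circ\prime}(0+)\ge0\iff\beta\le\beta_0.\tag{17}$$

**Step 1: the maximizing cap is unique and balanced.** Let $K_1,K_2$ be maximizing caps with support functions $h_1,h_2$. The body $\frac12(K_1+K_2)$ has support function $h=\frac12(h_1+h_2)$, and the computation in Proposition 6 shows that its area is $V(h)$. Lemma 1(c) gives $\mathcal A(h)\le m=\mathcal A(h_1)=\mathcal A(h_2)$. By Proposition 8, $K_1$ and $K_2$ are translates.

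In particular, a maximizing cap is a translate of its mirror image. Let $K_\beta$ be the centred maximizing cap, and let $h_\beta$ be its support function, which is even. Apply (11) and Lemma 9 to $\pm\psi$, for $\psi\in C_c^\infty(0,\beta)$. This gives (15), so $h_\beta$ is balanced.

**Step 2: if $h_\beta$ has $v=\beta$, then $h_\beta=h^\circ$ and $\beta\le\beta_0$.** Here $\mu=0$ and $r=a$. By (2), $sb'=-1-cb$, with $b(\beta)=c/s^2$. Solving this equation gives (16). So $h_\beta$ and $h^\circ$ have the same $r$, and they differ by $k|\sin\theta|$ for a constant $k$. By (1), their functions $a$ differ by $2k\sin t/s^2$, so $k=0$. Finally, $D^\circ=D\ge0$ and $D(0)=0$, so (17) gives $\beta\le\beta_0$.

**Step 3: if $h_\beta$ has $v<\beta$, then $(h_\beta,u,\vartheta)$ solves (6).** By (13) and (15), only the equation on $(0,\vartheta)$ remains to be proved.

On $(\vartheta,v)$ we have $D''+D=1-\bar a$, which is nonincreasing and nonconstant. Lemma 10 gives $\bar a(\vartheta+)<1$. Hence $\bar a<1$ on $(0,\vartheta)$.

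Let $G(\theta)$ be the minimum of $z\cdot n_\theta$ over the right tail. Then $G''+G=-\mu$ on $(0,\vartheta)$. By Lemma 7, the function $\Delta=G-H$ is nonnegative on $[0,\vartheta]$. It vanishes at both endpoints and $\mu$-almost everywhere.

Suppose $(t_1,t_2)$ is a component of $\{\Delta>0\}$. There $\mu=0$, so $\Delta''+\Delta=1-\bar a>0$. But with $k=\pi/(t_2-t_1)>1$, integration by parts gives
$$\int_{t_1}^{t_2}(\Delta''+\Delta)\sin\big(k(t-t_1)\big)\,dt=(1-k^2)\int_{t_1}^{t_2}\Delta\sin\big(k(t-t_1)\big)\,dt<0 .$$
This is a contradiction. So $G=H$, and $\mu=(1-r)\,dt$ on $(0,\vartheta)$. Now (15) gives $r=\frac12(1+\bar a)$ there.

**Step 4: the functions described in the Theorem are balanced.** Let $\beta\le\beta_0$. By (16), (17) and Lemma 10, $D^\circ\ge0$ on $[0,\beta]$. By $(\ast)$, no parameter of $h^\circ$ is right-hidden. So $u=0$, $v=\beta$ and $\mu=0$, and $h^\circ$ is balanced.

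Next let $(h,\varphi,\vartheta)$ be any triple as in (ii) that solves (6). Then $r\le a+\frac12$, so (2) and symmetry give $h\in\mathcal C$. Put $D(\theta)=p(\beta-\varphi)\cdot n_\theta-H(\theta)$. It satisfies $D(\vartheta)=D'(\vartheta)=D(\beta-\varphi)=0$. By Lemma 10, $D\ge0$ on $[\vartheta,\beta-\varphi]$ and $\bar a<1$ on $(0,\vartheta)$. Thus $r<1$ on $(0,\vartheta)$, and
$$D(\theta)=\int_\theta^\vartheta(1-r(t))\sin(t-\theta)\,dt>0\qquad(0\le\theta<\vartheta).$$
So $\beta-\varphi$ is not right-hidden, while every later parameter is, by $(\ast)$. Hence $v=\beta-\varphi$, and $\vartheta$ is the angle defined in Section 5. In particular, $h$ determines $\varphi$ and $\vartheta$.

By (2), $B([0,\vartheta])$ is a convex arc from the line $y=0$ to $p(v)$, with tangent lines $\ell_\theta$. By Lemma 7 it is the right tail. So $\mu=(1-r)\mathbf 1_{(0,\vartheta)}dt$ on $(0,\beta)$, and $h$ is balanced.

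**Step 5: they equal $h_\beta$.** Let $h$ be $h_\beta$ or a function from Step 4. If $\beta=\pi/2$, then $h$ has $0<u<v<\beta$, by Steps 2 and 4. So Lemma 9 applies without any restriction on $\psi$ near $\pm\beta$.

By the boundary conditions, the derivative of $V$ at $h$ in a direction $\psi$ with $\psi(0)=0$ is $\int_{-\beta}^\beta r\psi$. By (15) and its mirror image, the derivative of $|N|$ is the same. So the derivative of $\mathcal A$ at $h$ towards any member of $\mathcal C$ is zero.

By Proposition 8, $h$ is the unique even maximizer of $\mathcal A$ on $\mathcal C$. Hence all these functions coincide. For $\beta\le\beta_0$ this proves (4). For $\beta>\beta_0$, Steps 2 and 3 show that (6) has a solution, and we have just shown that it is unique.

**Step 6: the value of $m$.** Take $h=h_\beta$. The direction $\psi=H$ dilates the niche by the factor $1+\varepsilon$. So Lemma 9 and (15) give $|N(h)|=\int_0^\beta Hr$. Also $|K_\beta|=\frac12\int h\,d\sigma=h'(0+)+\int_0^\beta hr$. Therefore
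$$m=h'(0+)+\int_0^\beta r=h(\beta)\cot\beta+\int_0^\beta h.\tag{18}$$

## 8. Proof of the Theorem

It remains to pass from caps back to sofas. Write $h=h_\beta$ and $K=K_\beta$. The point $E=(x_E,0)$, with $x_E=h(\beta)/s$, is the rightmost point of $K$. By Lemma 1(a), $x_1\le x_E$.

We claim that every point $P=(x,\nu(x))$ with $\nu(x)>0$ is interior to $K$. By symmetry, it suffices to prove $P\cdot n_\theta<h(\theta)$ when $x\ge0$ and $0\le\theta\le\beta$.

If $P$ is on the right tail, then $P=B(t)$ with $0<t\le\vartheta$. So $P+n_t\in K$, and $P\cdot n_\theta\le h(\theta)-\cos(\theta-t)<h(\theta)$.

Otherwise $P=p(t_0)$ with $u<t_0<v$. Following the graph of $\nu$ from $P$ to $E$ gives
$$E-P=\int_{t_0}^v(a\,e_t+b\,e_{t-\beta})\,dt+\int_{(0,\beta)}e_t\,d\mu(t)+(x_E-x_1)e_0 .$$
Take the scalar product with $-n_\theta$. The term containing $b$ is strictly negative, and the last term is at most $0$. By (15),
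$$(P-E)\cdot n_\theta<\int_\theta^\beta r(t)\sin(t-\theta)\,dt=h(\theta)-E\cdot n_\theta .$$
This proves the claim.

Write $K=\{|x|\le x_E,\ 0\le y\le f(x)\}$, where $f$ is concave and continuous. By the claim, $\nu<f$ on $(-x_E,x_E)$. Therefore
$$S(h)=\{|x|\le x_E,\ \nu(x)\le y\le f(x)\}$$
is compact and connected, is the closure of its interior, and has area $m$.

For each $t\in[0,\beta]$, the set $S(h)$ lies in the hallway with inner corner $p(t)$ and normals $n_t,n_{t-\beta}$. This hallway depends continuously on $t$. Since $Y(0)=Y(\beta)=0$, the set lies in the first arm at $t=0$ and in the second arm at $t=\beta$. So $S(h)$ is a sofa, and Lemma 3 gives $\alpha(\beta)=m$. Now (18) is (3), and substituting (4) gives (5).

Finally, let $S$ be any sofa of area $m$. By Lemmas 3 and 1(b), after a rigid motion its cap is a maximizer. By Proposition 4 and Step 1 of Section 7, we have $\gamma=0$, and after a translation this cap is $K_\beta$. Hence $S\subset S(h_\beta)$, and the two sets have equal area. Since $S$ is closed and $S(h_\beta)$ is the closure of its interior, $S=S(h_\beta)$. ∎
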